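# Weight modules of admissible affine vertex algebras in arbitrary rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the blocks of the category of weight modules over the simple affine vertex algebra $L_k(\mathfrak g)$, for every simple Lie algebra $\mathfrak g$ and every admissible level $k$. Each block is given by an explicit quiver with quadratic relations, attached to an affine hyperplane arrangement. This settles both parts of a conjecture of Arakawa, Creutzig and Kawasetsu. Finite-length projective covers always exist. The conjectured equivalence with the unrolled small quantum group holds for $\mathfrak{sl}_2$ and for $\mathfrak{sl}_3$ with denominator 2, and fails at every other non-integral principal admissible level.

## 1. Introduction

Let $\mathfrak g$ be a simple complex Lie algebra of rank $r$ with Cartan subalgebra $\mathfrak h$. Let $k$ be an admissible level with denominator $q$. We assume $q\ge2$ throughout, since $q=1$ is the classical rational case. The level is *principal* if $q$ is prime to the lacing number.

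Let $\mathcal W$ be the category of finitely generated $L_k(\mathfrak g)$-modules on which $\mathfrak h$ acts semisimply and $L_0$ acts locally finitely, with finite-dimensional joint generalized eigenspaces. Conformal weights need not be bounded below.

**Conjecture** [ACK, Conjecture 1.1]. *Let $k$ be principal admissible.*

1. *Every simple object of $\mathcal W$ has a projective cover of finite length.*
2. *The principal block of $\mathcal W$ is equivalent to that of the unrolled small quantum group of the Langlands dual of $\mathfrak g$ at $\zeta=e^{\pi i(k+h^\vee)}$.*

**Previous results.** The conjecture was proved for $\mathfrak{sl}_2$ in [ACK]. For $\mathfrak{sl}_2$ the tensor structure, rigidity and a relation to quantum $\mathfrak{sl}_{2|1}$ followed [C, CMY, NORW, CL].

In higher rank, the known results describe category $\mathcal O$ [A1], the Zhu algebra [AvE], the simple modules [FT, KR], and extensions between lower bounded modules [ACK]. For $\mathfrak{sl}_3$, some logarithmic modules were constructed in [ACG], and the projectives at $k=-3/2$ were conjectured in [CRR]. To my knowledge, outside free-field examples, neither the principal block nor the existence of projectives was known in higher rank.

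### The results

Let $\mathcal A$ be a locally finite family of hyperplanes in a real affine space $X$, with bounded chambers. Repetitions are allowed. For each $H\in\mathcal A$, let $\bar\alpha_H$ be the linear part of an equation of $H$. For a chamber $C$, let $C^H$ be the chamber separated from $C$ by $H$ alone, if there is one.

Define $\operatorname{Rep}(\mathcal A)$ to be the category of finite-dimensional complex vector spaces $V=\bigoplus_CV_C$ with operators $u_H$ such that
$$
u_HV_C\subset V_{C^H},\qquad u_Hu_{H'}=u_{H'}u_H,\qquad \sum_H\bar\alpha_H\otimes u_H^2=0. \tag{1}
$$
Here $V_{C^H}=0$ if $C^H$ does not exist. Rescaling the $\bar\alpha_H$ gives an equivalent category.

Regard an affine root $\alpha=\bar\alpha+n\delta$ as the function $\xi\mapsto\bar\alpha(\xi)+n$ on $E=\mathfrak h_{\mathbb R}$. For a weight $\lambda$ of level $k$, let $\mathcal H_\lambda$ be the arrangement of zero sets of the *non-integral* real roots, those with $\langle\lambda,\alpha^\vee\rangle\notin\mathbb Z$. Its chambers are bounded, because for long $\alpha$ the roots $\alpha$ and $\alpha+\delta$ are not both integral.

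Call an intersection $X$ of hyperplanes *generic* if it lies in exactly $\operatorname{codim}X$ of them. The other hyperplanes meeting $X$ cut out a family $\mathcal H_\lambda^X$ in $X$, counted with repetitions.

**Theorem A.** *Let $k$ be admissible.*

1. *If the simple highest weight module $L(\lambda)$ lies in $\mathcal W$, its block is equivalent to $\operatorname{Rep}(\mathcal H_\lambda)$. Distinct $\lambda$ give distinct blocks.*
2. *Every block of $\mathcal W$ is equivalent to a block of $\operatorname{Rep}(\mathcal H^X_\lambda)$, for some such $\lambda$ and some generic $X$.*

**Theorem B.** *Every object of $\mathcal W$ has finite length, a projective cover and an injective hull. Its Loewy length is at most $2r+1$, and the Jordan blocks of $L_0$ on it have size at most $r+1$. In particular, part 1 of the conjecture holds at all admissible levels.*

The projective covers are given explicitly in Lemma 2.2.

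**Theorem C.** *For principal admissible $k$ with $q\geq 2$, the following are equivalent.*

- (a) *Part 2 of the conjecture holds.*
- (b) *Every projective object of the principal block is injective.*
- (c) *Either $\mathfrak g=\mathfrak{sl}_2$, or $\mathfrak g=\mathfrak{sl}_3$ and $q=2$.*

*When these conditions fail, $\mathcal W$ admits no rigid tensor structure.*

**Example.** At a principal level, the principal block corresponds to the hyperplanes $\bar\alpha=n$ with $q\nmid n$. For $\mathfrak{sl}_3$ the vacuum chamber is a hexagon, and its projective cover has Loewy layers of lengths $1,6,10,6,1$. An adjacent triangle gives layers $1,3,4,3,1$ if $q=2$. If $q\ge3$, it gives layers $1,3,3,1$ with the vacuum module as socle, and this projective is not injective.

**Method and credit.** We first allow $\mathfrak h$ to act non-semisimply. Ore localization then computes enough Ext groups to bound the algebra of a block from above. Mathieu's twisted localization [M] gives families that bound it from below. A 2-cocycle remains, and higher Ext groups trivialize it.

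Passing through non-semisimple Cartan actions is an idea from the appendix of [ACK]. Our wall crossing is a form of the twisting functors used in [A2]. Relations resembling (1) occur for hypertoric algebras [BLPW, MW] and for differential operators on projective space [GS].

## 2. The categories $\operatorname{Rep}(\mathcal A)$

Let $n=\dim X$, and let $d(C,D)$ be the number of hyperplanes separating $C$ and $D$. Write $C^T$ for the chamber separated from $C$ by exactly the set $T$. If $C^T$ exists for all $T\subset S$, these chambers form a *cube* with *direction set* $S$. Let $\Delta_C$ be the simplicial complex of direction sets of cubes containing $C$.

**Lemma 2.1.** *A set $S$ belongs to $\Delta_C$ if and only if the forms $\bar\alpha_H$ for $H\in S$ are independent and some point of $\bar C$ lies on exactly the hyperplanes in $S$. In that case the cubes with direction set $S$ correspond to the chambers cut out on $\bigcap_{H\in S}H$.*

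*Proof.* Let $S\in\Delta_C$. Consider the open convex set of points on the same side as $C$ of every $H\notin S$. The equations of $S$ map it to a convex subset of $\mathbb R^S$ meeting every open orthant. By the separation theorem, such a subset contains a neighbourhood of $0$. This gives the independence and the point. The converse and the last assertion are immediate. ∎

Let $\mathbb C[\Delta_C]$ be the polynomial ring in the $u_H$ modulo the monomials whose support is not in $\Delta_C$. Put
$$
\Gamma_C=\mathbb C[\Delta_C]\Big/\Big(\sum_H\bar\alpha_H(h)u_H^2\ :\ h\text{ parallel to }X\Big).
$$
Write $u_T=\prod_{H\in T}u_H$.

**Lemma 2.2.**

1. *$\Gamma_C$ is finite-dimensional and vanishes in degrees above $2n$.*
2. *$\operatorname{Rep}(\mathcal A)$ has one simple object for each chamber $C$. It is one-dimensional, with projective cover $\Gamma_C$ and injective hull $\Gamma_C^*$. The blocks correspond to the components of the graph with edges $\{C,C^H\}$.*
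3. *If $\Gamma_C$ is nonzero in degree $2n$, every vertex of $\bar C$ lies on exactly $n$ hyperplanes.*

*Proof.* (1) Suppose a monomial with support $T\in\Delta_C$ is divisible by $u_H^3$. By independence, some relation expresses $u_H^2$ through squares of variables outside $T$. Substituting it enlarges the support. Hence $\Gamma_C$ is spanned by monomials with exponents at most 2 and support of size at most $n$.

(2) Place a monomial at $C^T$, where $T$ is the set of variables with odd exponent. The monomials for which $C^T$ does not exist generate exactly the ideal defining $\mathbb C[\Delta_C]$. Thus $\Gamma_C$ represents the exact functor $V\mapsto V_C$. In particular the $u_H$ are nilpotent on every object, and the assertions follow.

(3) Degree $2n$ is spanned by the $u_T^2$ with $T\in\Delta_C$ and $|T|=n$. These $T$ are the vertices of $\bar C$ lying on exactly $n$ hyperplanes. An edge at such a vertex corresponds to a subset $T'$ of size $n-1$. Multiply the relation for $h$ along this edge by $u_{T'}^2$. If the other endpoint lies on more than $n$ hyperplanes, we get $u_T^2=0$. Otherwise the monomials of the two endpoints are nonzero multiples of each other. The claim follows because the edge graph of a polytope is connected. ∎

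The cubes form a cubical complex $Y$. The union of the cubes whose direction sets contain $S$ has the form $Y_S\times[0,1]^S$. By fixing a side of each $H\in S$, we view $Y_S$ as a subcomplex of $Y=Y_\emptyset$.

## 3. A recognition theorem

Let $\mathcal H$ be an arrangement in $E$ without repetitions and with bounded chambers. Let $\mathcal T$ be a $\mathbb C$-linear abelian category of finite-length objects. Suppose its simple objects $L_C$ are indexed by the chambers, with $\operatorname{End}L_C=\mathbb C$. Let $z:\mathfrak h\to\operatorname{End}(\mathrm{id}_{\mathcal T})$ be a linear map whose values vanish on simple objects. We impose four conditions.

**(R1)** $\operatorname{Ext}^1(L_C,L_D)$ is $\mathbb C$ if $d(C,D)=1$, and is zero otherwise.

Write $Z_{C,H}$ for the nonsplit extension with head $L_C$ and socle $L_{C^H}$. By Gabriel's theorem, $\mathcal T$ is the category of finite-dimensional discrete modules over a quotient $\Lambda$ of the completed path algebra with arrows $C\to C^H$. Let $J$ be its radical and $1_C$ its vertex idempotents.

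**(R2)** Let $d(C,D)=2$. If $C,D$ are opposite corners of a square, the two paths of length two from $C$ to $D$ are nonzero scalar multiples of each other modulo $J^3$. Otherwise the unique such path lies in $J^3$.

For a cube $\sigma$ with direction set $S$, put $R_\sigma=\mathbb C[[x_H:H\in S]]$, with maximal ideal $\mathfrak m$.

**(R3)** For each cube $\sigma$ there is a *family*: a system of objects $\mathcal E_n$ with actions of $R_\sigma/\mathfrak m^n$, such that $\mathcal E_{n+1}/\mathfrak m^n\mathcal E_{n+1}=\mathcal E_n$. The space $1_D\mathcal E_n$ is free of rank one for $D\in\sigma$ and zero for other $D$. The endomorphism $z(h)$ acts as $\sum_{H\in S}\bar\alpha_H(h)x_H$.

**(R4)** One of the following holds.

- (a) Every component of every $Y_S$ is contractible.
- (b) $\mathcal T$ is a Serre subcategory of an abelian category $\mathcal M$ in which $\operatorname{Ext}^i_{\mathcal M}(L_D,Z_{C,H})=0$ for all $i$, whenever $C$ and $D$ are on the same side of $H$.

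**Proposition 3.1.** *Under these conditions, $\mathcal T$ is the category of finite-dimensional $V=\bigoplus V_C$ with commuting nilpotent operators $u_H$ such that $u_HV_C\subset V_{C^H}$. Moreover $z(h)=\sum_H\bar\alpha_H(h)u_H^2$. Thus the full subcategory on which $z=0$ is $\operatorname{Rep}(\mathcal H)$.*

*Proof.* **Step 1: an upper bound.** A path from $C$ is a word in the hyperplanes. By (R2), in $\operatorname{gr}_J\Lambda$ its letters can be reordered up to a nonzero scalar, and it vanishes if some reordering is not a path. It is therefore determined up to a scalar by its commutative monomial, and it vanishes unless its support lies in $\Delta_C$.

Let $y_H$ be the loop of length two at $C$ crossing $H$. It follows that $1_D\Lambda1_C=0$ unless $C,D$ are opposite corners of a cube $\tau$. In that case fix a shortest path $p$ from $C$ to $D$. Then $1_D\Lambda1_C$ is topologically spanned by the ordered monomials $p\,y^m$ for which $\tau$ and the support of $m$ together span a cube.

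**Step 2: one cube.** Let $\Lambda_\sigma$ be the quotient of $\Lambda$ by the idempotents outside $\sigma$. For $C\in\sigma$, the family in (R3) gives a homomorphism
$$1_C\Lambda_\sigma1_C\longrightarrow R_\sigma .$$
It is onto, because its image contains the $z(h)$ and the $\bar\alpha_H$ are independent. By Step 1, it sends $J^{2n}$ into $\mathfrak m^n$, and its source modulo $J^{2n}$ has dimension at most $\dim R_\sigma/\mathfrak m^n$. So it is an isomorphism, and the $y_H$ generate $\mathfrak m$.

Each $x_H$ thus defines a central element of $\Lambda_\sigma$, namely $z(h)$ for a suitable $h$. If $\tau$ is a face of $\sigma$, the map $\Lambda_\sigma\to\Lambda_\tau$ preserves $z$. Hence it sends $x_H$ to $x_H$ if $H$ is a direction of $\tau$, and to $0$ otherwise.

**Step 3: gluing.** For a cube $\tau$, put $R(\tau)=\varprojlim_{\sigma\supset\tau}R_\sigma$. This is the ring of series in those monomials $x^m$ whose support, together with $\tau$, spans a cube.

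Step 2 gives a map $1_C\Lambda1_C\to R(C)$. The image of $y_H$ vanishes on cubes without the direction $H$, and generates the maximal ideal on the edge crossing $H$. It is therefore a unit times $x_H$. By Step 1, the map is an isomorphism.

Let $C,D,\tau,p$ be as in Step 1. In each $\Lambda_\sigma$ with $\sigma\supset\tau$, the product of $p$ with its reverse is a unit times a monomial. Hence $p$ freely generates $1_D\Lambda_\sigma1_C$ over $R_\sigma$. The elements $p\,x^m$ allowed by Step 1 are consequently a topological basis of $1_D\Lambda1_C$, and
$$\Lambda\hookrightarrow\prod_\sigma\Lambda_\sigma .$$
So the $x_H$ are central in $\Lambda$, we have $z(h)=\sum\bar\alpha_H(h)x_H$, and $1_D\Lambda1_C$ is free of rank one over $R(\tau)$. Also, $\Lambda$ acts faithfully on the collection of all families.

**Step 4: a cocycle.** Rescale the arrows $p_{CD}:C\to D$ by units so that both loops along each edge crossing $H$ equal $x_H$. For an oriented square $\tau$ with vertices $0,1,2,3$, write
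$$p_{12}p_{01}=\omega(\tau)\,p_{32}p_{03},\qquad \omega(\tau)\in R(\tau)^\times .$$

On the family of a cube $\sigma$, the arrows act by elements $g_{CD}\in R_\sigma$ with $g_{CD}g_{DC}=x_H$. There $\omega$ is the coboundary of $g_{CD}/\sqrt{x_H}$. So $\omega$ is a multiplicative 2-cocycle on $Y$. Rescaling opposite arrows by inverse units changes it by a coboundary. We claim that $\omega$ is a coboundary.

Write $\omega=\omega_0\exp(\sum_{m\ne0}\omega_mx^m)$. Here $\omega_0$ is a $\mathbb C^\times$-valued cocycle on $Y$. If $m$ has support $S$, then $\omega_m$ is a $\mathbb C$-valued cocycle on $Y_S\times[0,1]^S$, which retracts to $Y_S$. Each of these can be trivialized separately. It therefore suffices to prove the following for all $S$ and $n$, including $S=\emptyset$:

> On each component of $Y_S$, the image of $\omega$ in $R^\times$ is a coboundary, where $R=\mathbb C[[x_H:H\in S]]/\mathfrak m^n$.

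Under (R4a) this is clear.

**Step 5: triviality under (R4b).** For a cube of $Y_S$ at $C$ with direction set $T$, let $\sigma$ be the cube at $C$ with direction set $S\cup T$. Put
$$M(C,T)=\Lambda_\sigma1_C\otimes_{R_\sigma}R,$$
where $x_H\mapsto0$ for $H\in T$. This module is $R$-free, with one basis vector at each vertex of $\sigma$. For $H\in T$, right multiplication by the arrow $C\to C^H$ gives an exact sequence
$$
0\to M(C^H,T\setminus\{H\})\to M(C,T)\to M(C,T\setminus\{H\})\to0. \tag{2}
$$

The module $M(C,\{H\})$ is filtered by modules $Z_{D,H}$ with $D$ on the same side of $H$ as $C$. To see this, filter first by powers of $\mathfrak m$, and then by the distance from $C$ in the directions $S$.

Fix a base vertex $C_*$ in the component. Define the $R$-modules
$$F_C=\operatorname{Ext}_{\mathcal M}^{d(C_*,C)}\big(M(C_*,\emptyset),M(C,\emptyset)\big).$$
If $C$ and $C_*$ are on the same side of $H$, then (R4b) shows that the connecting map $F_C\to F_{C^H}$ of (2) is an isomorphism. Since $F_{C_*}=R$, every $F_C$ is free of rank one. Choosing bases attaches a unit of $R$ to each edge directed away from $C_*$.

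For a square, take its corner $C$ nearest $C_*$. The sequences (2) for $T=\{H,H'\}$ and its subsets form a $3\times3$ diagram. It commutes, except that the square of injections commutes only up to $\omega$. Connecting maps in a commutative $3\times3$ diagram anticommute. Hence $-\omega$ is a coboundary.

The constant cochain $-1$ is also a coboundary. Indeed, order the hyperplanes, and give the edge $C\to C^H$ the sign $(-1)^j$, where $j$ counts the $H'<H$ separating $C$ from $C_*$. This proves the claim.

We may now take $\omega=1$. Let $u_H$ be the sum of the arrows crossing $H$. Then the $u_H$ commute and $u_H^2=x_H$. These relations reduce every path to zero or to a basis element from Step 3, so there are no further relations. ∎

## 4. Localization

Let $U=U(\hat{\mathfrak g})$. Let $\mathcal M$ be the abelian category of all weak $L_k(\mathfrak g)$-modules, with no grading or finiteness condition. These are the smooth level $k$ modules on which the maximal ideal $I\subset V^k(\mathfrak g)$ acts by zero. From now on, Ext means Yoneda Ext in $\mathcal M$. A *weight* is a joint generalized eigenvalue of $\mathfrak h$, the central element, and $-L_0$.

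A real root vector $e=e_\beta$ is locally ad-nilpotent, so its powers form an Ore set. On a simple module, $e$ is either injective or locally nilpotent. If $e$ is bijective on $M$, Mathieu's twist $\Theta_cM$ is the same space, with $y\in\hat{\mathfrak g}$ acting by
$$e^{-c}ye^{c}:=\sum_{j\ge0}\binom{-c}{j}(\operatorname{ad}e)^j(y)\,e^{-j}.$$
After extension of scalars, $c$ may lie in any commutative $\mathbb C$-algebra.

Call a finite set $\Sigma$ of real roots *commuting* if its root vectors commute. Iterating the constructions gives $M[e_\Sigma^{-1}]$ and $\Theta_c^\Sigma M$.

**Lemma 4.1.** *Localization and twisting preserve $\mathcal M$. The twist $\Theta_c^\Sigma$ adds $\sum c_\beta\beta$ to the action of $\mathfrak h$ and $-L_0$.*

*Proof.* For an operator $y$ on which $\operatorname{ad}e$ is nilpotent,
$$ye^{-n}=\sum_{j\geq 0}\binom{n+j-1}{j}e^{-n-j}(\operatorname{ad}e)^j(y).$$
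Taking $y\in\hat{\mathfrak g}$ shows that $M[e^{-1}]$ is smooth. By the commutator formula, the span of the modes of elements of $I$ is stable under $\operatorname{ad}e$. This action is locally nilpotent, since it shifts the $\mathfrak h$-weight of a state without raising its conformal weight. Taking $y$ in this span shows that $I$ acts by zero on $M[e^{-1}]$.

The twist over $\mathbb C[c]$ is smooth by its defining formula. For integer $c$ it is conjugation by $e^c$. The vanishing of $I$ and the formulas for $\mathfrak h$ and $L_0$ therefore hold for all integers $c$. On each vector they are polynomial identities in $c$, so they hold identically. ∎

**Lemma 4.2.** *If $e$ is locally nilpotent on $A$ and bijective on $B$, then $\operatorname{Ext}^i(A,B)=0$ for all $i$.*

*Proof.* Localization is an exact endofunctor of $\mathcal M$, with a natural map $\eta_M:M\to M[e^{-1}]$. Any extension class $\kappa$ satisfies $\eta_B\circ\kappa=\kappa[e^{-1}]\circ\eta_A$. Here $\eta_B$ is invertible and $A[e^{-1}]=0$. ∎

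For $\xi\in E$, let $\Phi_\xi$ be the finite root system of real roots vanishing at $\xi$.

**Lemma 4.3.** *Suppose the non-integral roots in $\Phi_\xi$ are $\pm\beta_1,\dots,\pm\beta_m$, with the $\beta_i$ linearly independent. After changing signs, $\{\beta_i\}$ is commuting.*

*Proof.* Let $\gamma\ne\pm\beta_i,\pm\beta_j$ be a root in the plane of $\beta_i,\beta_j$. It is integral, so $s_\gamma$ permutes the $\pm\beta_l$. By independence, $s_\gamma$ fixes $\beta_l$ for $l\ne i,j$ and exchanges the lines of $\beta_i$ and $\beta_j$. Thus $\beta_i,\beta_j$ have equal length, and $\gamma$ is proportional to $\beta_i\pm\beta_j$.

The roots in the plane therefore have type $A_1\times A_1$, type $B_2$ with $\beta_i\perp\beta_j$, or type $A_2$. In type $B_2$ the roots $\beta_i,\beta_j$ are long, since otherwise their coroots would be sums of integral coroots. So the root vectors commute whenever $(\beta_i,\beta_j)\ge0$.

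If $(\beta_i,\beta_j)>0$, taking $\gamma=\beta_i-\beta_j$ gives $(\beta_i,\beta_l)=(\beta_j,\beta_l)$ for all $l\ne i,j$. Hence non-orthogonality is an equivalence relation. In each class, choose signs so that all members pair positively with one fixed member. All pairings are then nonnegative. ∎

## 5. Highest weight modules

We use three published results.

- **[A1, Main Theorem].** The $L_k(\mathfrak g)$-modules in category $\mathcal O$ are semisimple. If $L(\lambda)$ is an $L_k(\mathfrak g)$-module, then $\langle\lambda+\rho,\alpha^\vee\rangle\notin\mathbb Z_{\le0}$ for all positive real roots $\alpha$. Its integral root system is isomorphic to that of $k\Lambda_0$, which is irreducible affine with $r+1$ simple roots.
- **[AvE, Corollary 3.2].** A module over the Zhu algebra of $L_k(\mathfrak g)$ on which $\mathfrak n_+$ is locally nilpotent and $\mathfrak h$ is locally finite is a direct sum of simple highest weight modules.
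- **[KW].** For these $\lambda$, the character of $L(\lambda)$ is given by the Weyl–Kac formula, with the numerator summed over the integral Weyl group $W_\lambda$.

Apply the ordinary Weyl–Kac formula for the integral root system to that numerator. Its imaginary roots have multiplicity at most $r$, so we get
$$
\operatorname{ch}L(\lambda)=e^\lambda\,\chi\prod_{\beta>0\ \text{non-integral}}(1-e^{-\beta})^{-1}, \tag{3}
$$
where $\chi$ has nonnegative coefficients and constant term 1. The same formula holds for a regular dominant weight of a finite-dimensional reductive Lie algebra, and then $\chi$ is a finite sum.

On a finite iterated extension of weight modules, $\mathfrak h$ and $L_0$ act locally finitely. Their nilpotent parts are module endomorphisms. On an extension between $L(\lambda)$ and $L(\mu)$ these nilpotent parts vanish. This follows from Schur's lemma if $\lambda\ne\mu$, and from [AvE] applied to the top level if $\lambda=\mu$. The extension is then in $\mathcal O$, so
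$$\operatorname{Ext}^1(L(\lambda),L(\mu))=0. \tag{4}$$

Each alcove $a\subset E$ determines a positive system, a Weyl vector $\rho_a$, and simple highest weight modules $L_a(\lambda)$. Spectral flow and the finite Weyl group preserve $\mathcal M$. Hence all the statements above hold for every alcove.

### Crossing walls

Let $L=L_a(\lambda)\in\mathcal M$. Let $a'$ be the alcove across a simple root $\alpha$ of $a$.

If $\alpha$ is integral, then $L$ is integrable for the corresponding $\mathfrak{sl}_2$, and $L=L_{a'}(s_\alpha\lambda)$.

If $\alpha$ is not integral, there is a nonsplit exact sequence
$$0\to L_a(\lambda)\to L_a(\lambda)[e_{-\alpha}^{-1}]\to L_{a'}(\lambda+\alpha)\to0. \tag{5}$$
Indeed, put $f=e_{-\alpha}$, and let $v$ be the highest weight vector. Non-integrality makes $f$ injective on $L$. It also makes $e_\alpha f^{-n}v$ a nonzero multiple of $f^{-n-1}v$ for $n\ge1$. So $f^{-1}v$ generates the localization. Its image in the quotient is a nonzero highest weight vector for $a'$. The quotient lies in $\mathcal M$, so it is simple by [A1]. The sequence does not split, because $f$ is injective on the middle term.

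These two moves send $\nu=\lambda+\rho_a$ to $s_\alpha\nu$ and to $\nu$, respectively. The group $W_\lambda$ acts simply transitively on the chambers of the integral hyperplanes. For an alcove $b$, let $w_b\in W_\lambda$ carry the integral chamber containing $a$ to the one containing $b$. Then $L_b(w_b\nu-\rho_b)$ lies in $\mathcal M$, and depends only on the chamber $C$ of $\mathcal H_\lambda$ containing $b$. Denote this module by $L_C$, and call $\{L_C\}$ the *class* of $L$.

For a non-integral root $\beta$, the vector $e_\beta$ is locally nilpotent on $L_C$ if $\beta>0$ on $C$, and injective otherwise. So the $L_C$ are pairwise non-isomorphic. The classes partition the simple objects of $\mathcal M$ that are highest weight for some alcove. Each class has exactly one member that is highest weight for the standard alcove.

**Proposition 5.1.** *The finite-length modules in $\mathcal M$ with semisimple $\mathfrak h$-action and composition factors in the class $\{L_C\}$ form a category equivalent to $\operatorname{Rep}(\mathcal H_\lambda)$. There are no nonsplit extensions between members of different classes.*

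*Proof.* Let $\mathcal T\subset\mathcal M$ be the Serre subcategory of finite-length modules with factors $L_C$. Let $z(h)$ be the nilpotent part of $h$. We check (R1)–(R4).

Let $H$ be a wall of $C$, and let $\beta$ be its root that is positive on $C$. Sequence (5) gives
$$0\to L_{C^H}\to Z_{C,H}\to L_C\to0,\qquad Z_{C,H}=L_{C^H}[e_\beta^{-1}].$$
Let $L'$ be any simple object that is highest weight for an alcove inside a chamber $D$. If $C,D$ lie on the same side of $H$, then $\operatorname{Ext}^*(L',Z_{C,H})=0$ by Lemma 4.2. This includes (R4b).

Composing connecting maps along any shortest path from $D$ to an arbitrary chamber $C$ now gives isomorphisms
$$\operatorname{Ext}^{i-d(D,C)}(L',L_D)\xrightarrow{\ \sim\ }\operatorname{Ext}^i(L',L_C). \tag{6}$$
With (4), this proves (R1) and the statement about different classes.

Let $d(C,D)=2$. Apply $\operatorname{Ext}^*(-,L_D)$ to the radical sequence of $\Lambda1_C/J^21_C$. This identifies the dual of $1_D(J^2/J^3)1_C$ with the kernel of the Yoneda product
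$$\bigoplus_B\operatorname{Ext}^1(L_B,L_D)\otimes\operatorname{Ext}^1(L_C,L_B)\to\operatorname{Ext}^2(L_C,L_D).$$
By (6), the target is one-dimensional and each nonzero summand maps isomorphically onto it. This proves (R2).

For a cube $\sigma$, Lemmas 2.1 and 4.3 give a commuting set $\Sigma$ of roots defining its hyperplanes. Let $C\in\sigma$ be the chamber on which they are all negative. Localizing one root at a time and using (5), we see that $L_C[e_\Sigma^{-1}]$ has the composition factors $L_D$ for $D\in\sigma$, each once. Tensor this module with $R_\sigma/\mathfrak m^n$ and twist with $c_\beta=\pm x_H$, choosing the sign by $\bar\beta=\pm\bar\alpha_H$. By Lemma 4.1 the result is a family as in (R3).

Proposition 3.1 now applies. ∎

Write the root of $H$ as $\bar\alpha_H+n_H\delta$. The nilpotent part of $L_0$ is
$$-\sum_Hn_Hu_H^2. \tag{7}$$
This holds on the families by Lemma 4.1, and hence everywhere by the faithfulness in Step 3.

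**Lemma 5.2.** *Let $\beta$ be a non-integral root with hyperplane $H$.*

1. *If $\beta<0$ on $C$ and $L_C[e_\beta^{-1}]$ has finite-dimensional weight spaces, then $H$ is a wall of $C$.*
2. *The vector $e_\beta$ is bijective on the module corresponding to $V\in\operatorname{Rep}(\mathcal H_\lambda)$ if and only if $u_H:V^{\beta>0}\to V^{\beta<0}$ is bijective.*

Here $V^{\beta>0}$ and $V^{\beta<0}$ are the sums of the $V_C$ on the two sides of $H$.

*Proof.* (1) Since $\bar C$ is a bounded rational polytope, Farkas' lemma writes a positive integer multiple of $-\beta$ as a nonnegative integer combination of the roots defining its walls. If $H$ is not a wall, (3) then shows that the multiplicities of $L_C$ are unbounded along the ray from its highest weight in the direction $\beta$. But $e_\beta$ identifies the corresponding weight spaces of the localization, which are therefore infinite-dimensional.

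(2) We show that each condition is equivalent to the existence of a filtration by modules $Z_{D,H}$ with $\beta>0$ on $D$. Such a filtration clearly implies both conditions.

If $e_\beta$ is bijective, the localization of a simple submodule is a submodule of this form, by (1). If $u_H$ is bijective, choose a nonzero homogeneous $v\in V^{\beta>0}$ killed by $u_H^2$ and by all other $u_{H'}$. Then $v$ and $u_Hv$ span a submodule of this form. In either case the quotient satisfies the same condition, and we use induction. ∎

## 6. Proof of Theorems A and B

Define $\mathcal W^\infty$ as we defined $\mathcal W$, but without finite generation. Let $\mathcal W^f$ be its subcategory of finite-length objects. The next lemma is known [AKR]; we include a short proof.

**Lemma 6.1.** *If $M\in\mathcal W^\infty$, then for each $\mu$ we have $M_{\mu+n\delta}=0$ for $n\gg0$.*

*Proof.* Take $h\in\mathfrak h$ with $(h,h)=1$, so that $[h_n,h_{-n}]=nk\ne0$. Each weight space is killed by $h_m$ for all large $m$. For a weight vector $v$, fixed $n>0$ and $m\gg0$, this gives
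$$0=h_{mn}(h_{-mn}h_n^mv)=mnk\,h_n^mv.$$
So $h_n$ is locally nilpotent, and hence $h_nh_{-n}$ is injective. For $n\gg0$ we have $h_nM_\mu=0$, so this injective operator kills $M_{\mu+n\delta}$. ∎

Consequently the graded contragredient, twisted by the Chevalley involution, is again a smooth $L_k(\mathfrak g)$-module (see [HLZ, §2]). It defines an exact, character-preserving duality $M\mapsto M^\vee$ on $\mathcal W^\infty$.

**Lemma 6.2.** *For each real root $\alpha$, every $M\in\mathcal W^\infty$ decomposes as $M'\oplus M''$. Both $e_\alpha$ and $e_{-\alpha}$ are bijective on every subquotient of $M'$. They are not both bijective on any nonzero subquotient of $M''$.*

*Proof.* Decompose $M$ under the $\mathfrak{sl}_2$ of $\alpha$, by generalized Casimir eigenvalue and by $\alpha^\vee$-weight modulo 2. On each piece, the eigenvalue of $e_\alpha e_{-\alpha}$ is a function of the weight. Let $M'$ be the sum of the pieces where this function has no zero on the coset, and $M''$ the sum of the others. They have the stated properties as $\mathfrak{sl}_2$-modules.

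The operators $e_{\pm\alpha}$ are locally nilpotent on $\hat{\mathfrak g}$, so they are bijective on $\hat{\mathfrak g}\otimes M'$. All pieces of this tensor product are therefore of the first kind. Hence $M'$ is a submodule. The same argument for $M^\vee$ shows that $M''$ is a submodule. ∎

Each indecomposable $M$ thus has a *type*: the set of $\alpha$ with $M=M'$. The type passes to nonzero subquotients and is constant on blocks. Highest weight modules have empty type.

For $\xi\in E$, let $\hat{\mathfrak g}_{\xi>s}$ be the sum of the root spaces, real or imaginary, with $\alpha(\xi)>s$. Let $\mathfrak l_\xi$ be the finite-dimensional reductive subalgebra containing the Cartan subalgebra and having roots $\Phi_\xi$. A weight module over it is *cuspidal* if all its root vectors act bijectively.

We use two results about weight modules with finite multiplicities over reductive Lie algebras.

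- **[F, Theorems 4.18 and 4.21].** A finitely generated module has finite length. A simple module is the simple quotient of a module parabolically induced from a simple cuspidal module.
- **[M].** For a simple cuspidal module $N$, there are a commuting basis $\Sigma'$ of the root lattice and a parameter $c'$ such that $\Theta^{\Sigma'}_{c'}N=N'[e_{\Sigma'}^{-1}]$, with $N'$ a simple highest weight module.

**Lemma 6.3.** *Every nonzero $M\in\mathcal W^\infty$ contains, for some $\xi$, a simple cuspidal $\mathfrak l_\xi$-module $N$ killed by $\hat{\mathfrak g}_{\xi>0}$.*

For simple $M$ this is contained in [FT]. Our proof adapts the depth argument of Moy and Prasad [MP].

*Proof.* Consider the pairs $(\xi,s)$ with $s\ge0$ such that $\hat{\mathfrak g}_{\xi>s}$ kills a nonzero vector. By smoothness such pairs exist. They form a union of closed bounded cells of the arrangement given by $s=0$ and the equations $\alpha(\xi)=s$. The $s$-coordinates of its vertices have bounded denominators. So we may choose a pair with $s$ minimal.

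Suppose $s>0$. Fix a basis of the root spaces with $\alpha(\xi)=s$. These finitely many vectors act as commuting operators on the invariants of $\hat{\mathfrak g}_{\xi>s}$. Choose a nonzero invariant weight vector $v$ killed by as many of them as possible. By maximality, no monomial in the remaining vectors kills $v$. Let $\Psi$ be the set of their roots.

If $0$ were in the convex hull of $\{\bar\alpha:\alpha\in\Psi\}$, some such monomial would have weight $n\delta$ with $n>0$. Its powers would contradict Lemma 6.1. Hence there is $\eta\in E$ with $\bar\alpha(\eta)<0$ for all $\alpha\in\Psi$. For small $\epsilon>0$, the vector $v$ is invariant for the pair $(\xi+\epsilon\eta,\,s-\epsilon^2)$. This contradicts minimality, so $s=0$.

For an invariant weight vector $v$, the module $U(\mathfrak l_\xi)v$ has finite multiplicities. By [F], it contains a simple cuspidal module over a Levi subalgebra, killed by the corresponding nilradical. Moving $\xi$ slightly in the direction defining that parabolic proves the lemma. ∎

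**Lemma 6.4.** *The submodule $L=UN$ is simple, of type $\Phi_\xi$. There are a linearly independent commuting set $\Sigma\subset\Phi_\xi$ and $c\in\mathbb C^\Sigma$ such that $\Theta_c^\Sigma L$ has a subquotient $L_a(\lambda)$ whose non-integral roots in $\Phi_\xi$ are exactly $\pm\Sigma$.*

*Proof.* By Lemma 6.2, the root vectors of $\mathfrak l_\xi$ are bijective on all subquotients of $L$. Those with $\alpha(\xi)>0$ are locally nilpotent.

Take $\Theta'=\Theta_{c'}^{\Sigma'}$ and $N'$ as in [M]. The twisted action of $\hat{\mathfrak g}_{\xi>0}$ still kills $N$. So the highest weight vector of $N'$ is highest weight for an alcove $a$ with $\xi\in\bar a$. By [A1], it generates a simple module $L_a(\lambda)$. Thus
$$\Theta'L=L_a(\lambda)[e_{\Sigma'}^{-1}],$$
which is simple over $U[e_{\Sigma'}^{-1}]$. The same is then true of $L$. Every $U$-submodule of $L$ is stable under the inverses, so $L$ is simple.

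The module $N'$ has bounded multiplicities, since all multiplicities of $N$ are equal. Its support contains a translate of $\mathbb N\Sigma'$. Its highest weight is regular dominant, so the finite-dimensional form of (3) applies. Boundedness forces the positive non-integral roots of $\Phi_\xi$ to be independent. The size of the support forces them to span $\mathbb R\Phi_\xi$. By Lemma 4.3, a choice of signs makes them a commuting set $\Sigma$.

Choose $c$ with $\sum_\Sigma c_\beta\beta=\sum_{\Sigma'}c'_\beta\beta$. Let $y$ be in the centralizer of $\mathfrak h$ in $U(\mathfrak l_\xi)$. For either commuting set, the trace of the twisted action of $y$ on $N_\mu$ is a polynomial in the weight shift $\gamma$. For $\gamma\in\mathbb Z\Sigma\cap\mathbb Z\Sigma'$, both polynomials equal $\operatorname{tr}(y\mid N_{\mu+\gamma})$. They therefore coincide.

These traces determine composition factors. So $N'$ is a subquotient of $\Theta^\Sigma_cN$, and $L_a(\lambda)$ is a subquotient of $\Theta_c^\Sigma L$. ∎

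In particular, every nonzero object of $\mathcal W^\infty$ has a simple submodule and, by duality, a simple quotient. The simple objects of empty type are highest weight for some alcove. With Proposition 5.1, this proves Theorem A(1) for $\mathcal W^f$.

### The other blocks

Let $\mathcal B$ be the block of $\mathcal W^f$ containing a simple module $L$. Take $\xi,\Sigma,\lambda$ and $\Theta=\Theta_c^\Sigma$ from Lemma 6.4. Let $\mathcal W^\Sigma$ consist of the objects of $\mathcal W^\infty$ on which all $e_\beta$ with $\beta\in\Sigma$ are bijective, and which have finite length over $U[e_\Sigma^{-1}]$. Then $\Theta$ is an autoequivalence of $\mathcal W^\Sigma$.

The objects of type $\Phi_\xi$ are the same in $\mathcal W^f$ and in $\mathcal W^\Sigma$. Hence $\mathcal B$ is a block of $\mathcal W^\Sigma$, and so is $\Theta\mathcal B$. The latter has empty type, and its $\mathfrak h$-weights are congruent to $\lambda$ modulo the root lattice.

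A simple object of $\Theta\mathcal B$ is the localization of any simple $U$-submodule. That submodule has empty type, so it belongs to a class with arrangement $\mathcal H_\lambda$. Localize it one root at a time. By Lemma 5.2(1) and (5), each composition factor becomes zero or has length two at each step. Thus $\Theta\mathcal B$ lies in $\mathcal W^f$, and hence in a single block equivalent to $\operatorname{Rep}(\mathcal H_\lambda)$.

Let $S$ be the set of hyperplanes of $\Sigma$. Their intersection $X$ is generic. By Lemma 5.2(2), $\Theta\mathcal B$ is a block of the full subcategory on which $u_H:V^{\beta>0}\to V^{\beta<0}$ is bijective for each $\beta\in\Sigma$ with hyperplane $H$.

For such a $V$, let $V^+$ be the sum of the $V_C$ on which every $\beta\in\Sigma$ is positive. It is supported on corners of cubes with direction set $S$. By Lemma 2.1, it is therefore graded by the chambers of $\mathcal H_\lambda^X$. It carries the operators $u_H$ for $H\notin S$, and $x_H=u_H^2$ for $H\in S$. We recover $V$ as
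$$V=V^+\otimes_{\mathbb C[x_H:H\in S]}\mathbb C[u_H:H\in S].$$

The last relation in (1), evaluated on vectors parallel to $X$, is the corresponding relation for $\mathcal H^X_\lambda$. Its remaining $|S|$ components just express the $x_H$ with $H\in S$ through the other operators. So $V\mapsto V^+$ is an equivalence with $\operatorname{Rep}(\mathcal H_\lambda^X)$. This proves Theorem A(2) for $\mathcal W^f$.

### Finite length

By Lemma 2.2, $\mathcal W^f$ has projective covers and injective hulls, and Loewy length at most $2r+1$. Each $\Delta_C$ has at most as many vertices as $\mathfrak g$ has roots. So the lengths of all indecomposable projectives are bounded by a constant $b$.

Let $M\in\mathcal W$ be generated by weight spaces of total dimension $d$. The head of any finite-length quotient has length at most $d$, so that quotient has length at most $bd$. Choose a quotient $M/M_1$ of maximal finite length. If $M_1\ne0$, it has a simple quotient, contradicting maximality. Therefore $\mathcal W=\mathcal W^f$.

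Finally, the operator (7) has degree two, so its $(r+1)$st power vanishes. A twist with complex parameter does not change the nilpotent part of $L_0$. This completes the proofs of Theorems A and B. ∎

## 7. Theorem C: (a) implies (b) implies (c)

In a rigid tensor category, projective objects are injective [EGNO, Proposition 6.1.3]. This applies to finite-dimensional weight modules over the unrolled quantum group. It proves (a)⇒(b), and shows that $\mathcal W$ cannot be rigid when (b) fails.

Assume (b). Each graded ring $\Gamma_C$ then has a one-dimensional socle, lying in its top degree $\ell_C$.

**The number $\ell_C$ is independent of $C$.** Consider the map $\Gamma_{C^H}\to\Gamma_C$ with $1\mapsto u_H$. It is nonzero, so its image contains the socle. It is not injective, since otherwise it would split. It therefore kills the socle of its source. Hence $\ell_{C^H}>\ell_C-1$, and symmetry gives $\ell_{C^H}=\ell_C$. Call the common value $\ell$.

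**The vacuum chamber.** The vacuum module corresponds to
$$C_0=\{\xi:\bar\alpha(\xi)<1\text{ for all roots }\bar\alpha\text{ of }\mathfrak g\}.$$
By Lemma 2.1, $\Delta_{C_0}$ consists of the linearly independent sets of the form $\{\bar\alpha:\bar\alpha(\xi)=1\}$ with $\xi\in\bar C_0$. The Weyl group acts on $\Gamma_{C_0}$, and $C_0$ is the only chamber it preserves. So the socle is located at $C_0$.

Let $T$ be a maximal face of $\Delta_{C_0}$. The element $u_T$ is nonzero. It is killed by $u_H$ for $H\notin T$, and then by $u_H^2$ for $H\in T$ because of the quadratic relations. The ideal it generates contains the socle, and its part at $C_0$ is spanned by $u_T^2$. Thus
$$u_T^2\ne0\quad\text{and}\quad\ell=2|T|\qquad\text{for every maximal face }T. \tag{8}$$

**Types $A_r,B_3,G_2,E_7,E_8$.** The affine Dynkin diagram contains a subdiagram $A_r$ with the affine node at one end. The corresponding vertex of the fundamental alcove lies on exactly $r$ non-integral hyperplanes, given by the positive roots of this $A_r$ that involve $\alpha_0$. So $\ell=2r$.

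By Lemma 2.2(3), every vertex of the arrangement lies on exactly $r$ hyperplanes. The hyperplanes through $\rho^\vee$ correspond to the positive roots whose height is not divisible by $q$. These include the $r$ simple roots, so every other height is divisible by $q$. This leaves only $A_1$, or $A_2$ with $q=2$.

**Type $C_r$ with $r\ge2$.** The chamber $C_0$ is a cube. Where two long roots take the value 1, so does their average, which is a short root. Thus $\Delta_{C_0}$ consists of $2r$ isolated points, and $\ell=2$. But degree two has dimension $2r-r>1$, a contradiction.

**Types $B_r,D_r$ with $r\ge4$, and $F_4$.** The vertices of $\Delta_{C_0}$ are the $f_0=2r(r-1)$ long roots $\pm\epsilon_i\pm\epsilon_j$. The point $(\frac23,\frac13,\frac13,0,\dots)$ and its signed permutations show that every pair at angle $60^\circ$ is an edge. So the number of edges satisfies $f_1\ge2(r-2)f_0$.

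The point $(\frac12,\frac12,\frac12,0,\dots)$ gives the face $\{\epsilon_1+\epsilon_2,\epsilon_1+\epsilon_3,\epsilon_2+\epsilon_3\}$. This face is maximal. Indeed, a further long root with value 1 forces another coordinate to be $\pm\frac12$, giving six roots in a four-dimensional space. So $\ell=6$.

The part of $\Gamma_{C_0}$ at $C_0$ is the face ring in the variables $x_H=u_H^2$, modulo $r$ independent linear forms. Let $h_i$ be its dimension in degree $i$ in these variables. Multiplication into the socle is a perfect pairing, so $h_1=h_2$. However,
$$h_1=f_0-r,\qquad h_2\ge f_0+f_1-rf_0+\binom r2\ge(r-3)f_0+\binom r2>h_1 .$$

**Type $E_6$.** Write the roots as $\epsilon_i-\epsilon_j$, $\pm2\eta$, and $\frac12(\pm\epsilon_1\pm\dots\pm\epsilon_6)\pm\eta$ with three plus signs in the bracket. Let $T'=\{\epsilon_1-\epsilon_j:2\le j\le5\}$. The corresponding face of $\bar C_0$ is the triangle
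$$\{(1,0,0,0,0,s;\,t):\ s\ge0,\ s+2|t|\le1\}.$$
On the open side $s=0$, the only further root with value 1 is $\epsilon_1-\epsilon_6$. At every other boundary point there are at least four further such roots, giving a dependent set.

So $T=T'\cup\{\epsilon_1-\epsilon_6\}$ is the only face properly containing $T'$, and it is maximal. Choose $h$ killed by $T'$ but not by $\epsilon_1-\epsilon_6$. Multiplying its relation by $u_{T'}^2$ gives $u_T^2=0$, contradicting (8).

This proves (b)⇒(c). ∎

## 8. Theorem C: (c) implies (a)

For $\mathfrak{sl}_2$ this is [ACK]. Let $\mathfrak g=\mathfrak{sl}_3$ and $q=2$, so $\zeta=\pm i$. The two signs give the same relations on modules with integral weights.

We use the unrolled quantum group of [CRR, §2]. It has generators $X_{\pm j},h_j$ for $j=1,2$, with $K_j$ acting as $e^{\pi ih_j/2}$. Besides the usual weight relations,
$$[X_j,X_{-l}]=\delta_{jl}\sin(\pi h_j/2),\qquad X_{\pm j}^2=0,\qquad (X_{\pm1}X_{\pm2})^2=(X_{\pm2}X_{\pm1})^2 .$$

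Identify $\mathfrak h$ with $\mathfrak h^*$, and let $Q$ be the root lattice. Let $\mathcal K$ be the arrangement of lines $v+\mathbb R\alpha$, where $\alpha$ is a root, $v\in Q$, and $(v,\alpha)$ is odd. In coordinates $a\alpha_1+b\alpha_2$, these are the lines on which $a$, $b$ or $a-b$ is an odd integer. So $\mathcal K$ is linearly equivalent to $\mathcal H_{k\Lambda_0}$. Its chambers are triangles and hexagons, and its vertices are $Q\setminus2Q$.

The following facts from [CRR, §§2–3] are stated in terms of $\mathcal K$.

- Weight modules have a character-preserving duality and satisfy BGG reciprocity.
- The simple objects $L_C$ of the principal block are one-dimensional, with weight the centre of a hexagon $C$, or three-dimensional, with weights the vertices of a triangle $C$.
- For a vertex $v$, the Verma module of highest weight $v+\rho$ has as factors the four chambers at $v$. Its Loewy diagram is a diamond, with head and socle at opposite chambers.
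- If $\alpha$ is the only positive root with $(\mu,\alpha)$ odd, the simple module of highest weight $\mu+\rho$ is four-dimensional. Its weights form the rhombus with short diagonal $[\mu,\mu+\alpha]$.

Let $\mathcal T$ be the category of finite-dimensional modules with factors $L_C$, allowing the $h_j$ to act non-semisimply. Let $z$ be their nilpotent part. We check the hypotheses of Proposition 3.1.

**(R1).** An extension of non-isomorphic simple modules is a weight module. If it is nonsplit, then it or its dual is a quotient of a Verma module. The diamonds therefore give (R1) for $C\ne D$.

For each $j$, the module $L_C$ has a weight $\mu$ such that $\mu\pm\alpha_j$ are not weights. In a self-extension, $\sin(\pi h_j/2)$ vanishes on that generalized weight space, so $z(h_j)=0$. The self-extension is thus a weight module, and lifting a highest weight vector splits it.

**(R3).** For the square at a vertex $v$, take the Verma module of highest weight $v+\rho+x_H\bar\alpha_H+x_{H'}\bar\alpha_{H'}$.

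For an edge, write the common wall as $[v,v+\alpha]\subset H$ with $\alpha>0$. Take the Verma module of highest weight $v+\rho+x_H\bar\alpha_H$ over $\mathbb C[[x_H]]$, and then its image in the simple quotient over $\mathbb C((x_H))$. That quotient has the same character as for a generic complex value of $x_H$. Since $\bar\alpha_H\perp\alpha$, the image is free of rank four. Its weights at $x_H=0$ are those of the two chambers adjacent to the wall, as required.

**(R2).** By BGG reciprocity, the multiplicity of $L_D$ in the projective weight module covering $L_C$ is the number of common vertices of $C$ and $D$. Let $d(C,D)=2$. Since $z(h)$ lies in $\prod_B1_BJ^21_B$, imposing $z=0$ does not change $1_D(J^2/J^3)1_C$. This space therefore has dimension at most one for a square, and is zero otherwise.

It remains to show that both paths across a square are nonzero in it. On the square family, the four arrows directed from head to socle act by units, and their reverses act by elements of $\mathfrak m$. Closed paths of length at least four then act in $\mathfrak m^2$. The $z(h)$ span $\mathfrak m/\mathfrak m^2$, so the two loops of length two at each corner span it as well. Each reverse arrow thus has order exactly one.

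A longer path from $C$ to $D$ inside the square uses more reverse arrows than a path of length two. Hence elements of $1_DJ^31_C$ have strictly higher order than those two paths. This proves (R2).

**(R4a).** The complex $Y$ is a tiling of the plane by rhombi. The other nonempty $Y_S$ are lines or points.

By Proposition 3.1, the principal block of the quantum group is $\operatorname{Rep}(\mathcal K)$. By Theorem A, so is the principal block of $\mathcal W$. ∎
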